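\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\C}{\mathrm C}
\newcommand{\Hd}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\title{Quasi-isometries of Dehn twist quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed, orientable surface of genus at least 3, and let $G_K$ be the quotient of its extended mapping class group by the $K$th powers of all Dehn twists. For sufficiently divisible $K$, we show that every quasi-isometry of $G_K$ lies at bounded distance from a left multiplication. It follows that $G_K$ is quasi-isometrically rigid and is its own abstract commensurator. This answers, for these surfaces, a question of Behrstock, Hagen, Martin and Sisto, which Mangioni and Sisto had answered for punctured spheres. We also prove the analogue of Ivanov's theorem for the quotient of the curve graph, for surfaces with any number of punctures. The proofs combine the sharing pairs of Brendle and Margalit with a lifting lemma for finite configurations of curves.
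\end{abstract}

\maketitle

\section{Introduction}

Let $\Mod(S)$ be the extended mapping class group of an orientable surface $S$, and let $N_K$ be the normal subgroup generated by the $K$th powers of all Dehn twists. The \emph{Dehn twist quotient} is the group
\[ G_K=\Mod(S)/N_K. \]
We will see that the large-scale geometry of $G_K$ determines all of its symmetries, as well as the exponent $K$. Except where we indicate otherwise, $S$ is closed and has genus $g\ge3$. A statement holds \emph{for deep $K$} if there is a $K_0$ such that it holds for every positive multiple $K$ of $K_0$.

These quotients arise in the theory of quantum representations, which Funar used to show that most of them are infinite \cite{Fu}. Dahmani described the structure of $N_K$ for deep $K$ \cite{Da}. Building on this, Dahmani, Hagen and Sisto proved that $G_K$ is acylindrically hyperbolic \cite{DHS}, and Behrstock, Hagen, Martin and Sisto proved that it is hierarchically hyperbolic \cite{BHMS}.

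\p{Quasi-isometries} Write $\QI(\Gamma)$ for the group of quasi-isometries of a finitely generated group $\Gamma$, modulo bounded distance, and $\Comm(\Gamma)$ for its abstract commensurator. With a few exceptions, both groups are equal to $\Mod(S)$ when $\Gamma=\Mod(S)$. For $\Comm$ this is due to Ivanov \cite{Iv}, and for $\QI$ to Behrstock, Kleiner, Minsky and Mosher \cite{BKMM} and to Hamenst\"adt \cite{Ha}. The proofs rely on the subgroups generated by commuting Dehn twists, and these become finite in $G_K$.

Behrstock, Hagen, Martin and Sisto asked whether $G_K$ is nevertheless quasi-isometrically rigid \cite[Question 3]{BHMS}. Mangioni and Sisto proved that it is for spheres with at least seven punctures, where they also computed the automorphisms and commensurations \cite{MS}. To our knowledge, no corresponding theorem was known in higher genus. We prove:

\begin{mthm}\label{main1}
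Let $S$ be a closed surface of genus $g\ge3$. For deep $K$ we have
\[ \QI(G_K)\cong\Comm(G_K)\cong\Aut(G_K)\cong G_K. \]
\end{mthm}

We deduce this from a more precise statement.

\begin{mthm}\label{main2}
Let $S$ be a closed surface of genus $g\ge3$. There is a $K_0$ with the following property. If $K$ and $K'$ are positive multiples of $K_0$ and $f\colon G_K\to G_{K'}$ is a quasi-isometry, then $K=K'$, and there is a unique $h\in G_K$ for which $d(f(x),hx)$ is bounded. The bound depends only on $G_K$ and the quasi-isometry constants of $f$.
\end{mthm}

\p{Rigidity} The first corollary answers the question above for closed surfaces of genus at least 3.

\begin{cor}\label{rigid}
For deep $K$, every finitely generated group quasi-isometric to $G_K$ has a homomorphism to $G_K$ with finite kernel and finite index image.
\end{cor}

\begin{cor}\label{alg}
For deep $K$, every isomorphism between finite index subgroups of $G_K$ is conjugation by a unique element of $G_K$. In particular, the orientation preserving subgroup of $G_K$ has outer automorphism group $\mathbb Z/2$.
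\end{cor}

\p{Curve graphs} Brendle and Margalit computed the commensurator of the Johnson kernel by passing from the group to the separating curves, and from these to all curves \cite{BM,BM2}. Their key idea is that a nonseparating curve can be recorded by two one-holed tori that contain it, a \emph{sharing pair}. It suits our problem because a quasi-isometry of $G_K$ sees one-holed tori but does not directly see nonseparating curves.

Let $\Hd$ be the graph whose vertices are the one-holed tori in $S$, with edges for disjointness. An \emph{embedding} of graphs is an injection that preserves both adjacency and non-adjacency.

\begin{thm}\label{finite}
For each finite set $A\subset\Hd$ there is a finite set $B\supset A$ such that every embedding $B\to\Hd$ agrees on $A$ with an element of $\Mod(S)$.
\end{thm}

We call a graph of curves with this property \emph{finitely rigid}. Aramayona and Leininger proved that the curve graph $\C(S)$ is finitely rigid \cite{AL}, and Huang and Tshishiku have studied finite rigidity for the graph of all separating curves \cite{HT}. We show that finite rigidity implies rigidity of the quotient by $N_K$. This gives two analogues of Ivanov's theorem on $\Aut(\C(S))$ \cite{Iv}.

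\begin{thm}\label{handlequot}
For deep $K$ we have $\Aut(\Hd/N_K)\cong G_K$.
\end{thm}

\begin{thm}\label{curvequot}
Let $S$ have genus $g\ge0$ and $p$ punctures, where $3g-3+p\ge2$ and $(g,p)\ne(1,2),(2,0)$. For deep $K$ we have $\Aut(\C(S)/N_K)\cong G_K$.
\end{thm}

For $g=0$ and $p\ge7$, Theorem~\ref{curvequot} is due to Mangioni and Sisto \cite{MS}.

\p{Remarks} Our overall plan, from top-dimensional flats to a graph of subsurfaces to a mapping class, is that of Mangioni and Sisto. It goes back to Bowditch's work on the Weil--Petersson metric \cite{Bo}. Mangioni and Sisto lift one particular rigid graph from $\C(S)/N_K$ to $\C(S)$, using its combinatorics on the sphere. We show that every configuration of bounded size lifts. This is what allows sharing pairs to be used in the quotient.

We do not treat quasi-isometries in genus 2, or for punctured surfaces of positive genus.

\p{Outline} Let $f$ be a quasi-isometry as in Main Theorem~\ref{main2}.

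\textbf{Step 1}\quad \textsl{Finite configurations lift from the quotient to $S$.} This is Lemma~\ref{glue}. We impose the incidences one at a time, bending the configuration along a curve whenever an incidence fails.

\textbf{Step 2}\quad \textsl{An embedding of a large finite subset of $\Hd$ acts on nonseparating curves.} In Sections~\ref{share} and~\ref{well} we check that sharing pairs, and the moves between them, are detected by finitely many vertices of $\Hd$.

\textbf{Step 3}\quad \textsl{Isomorphisms between quotients of $\Hd$ come from mapping classes.} We prove Theorem~\ref{finite} in Section~\ref{homeo} and combine it with Step 1 in Section~\ref{quot}.

\textbf{Step 4}\quad \textsl{The map $f$ induces such an isomorphism.} By the quasiflats theorem of Behrstock, Hagen and Sisto, $f$ permutes the coordinate rays of top-dimensional flats. In Section~\ref{qi} we recognize the rays that belong to one-holed tori.

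\textbf{Step 5}\quad \textsl{The map $f$ is close to the resulting mapping class.} This is done in Section~\ref{proofs}, using acylindricity.

Section~\ref{curves} contains the proof of Theorem~\ref{curvequot}.

\section{Background}\label{bg}

When $K$ is understood we write $N=N_K$ and $G=G_K$. A bar denotes an $N$--orbit.

\subsection{Curves and domains}

We fix a hyperbolic metric on $S$ and represent curves by simple closed geodesics. Two curves \emph{cross} if their geometric intersection number $i(\cdot,\cdot)$ is positive.

A \emph{domain} is a component of the complement of a possibly empty multicurve, other than a pair of pants. We normalize area so that a domain $U$ has area $|\chi(U)|$. Thus $S$ has area $2g-2$. The curve graph of $U$ is denoted $\C(U)$, with metric $d_U$. It is a Farey graph when $U$ is a one-holed torus or a four-holed sphere.

\p{Handles} A \emph{handle} is a domain that is a one-holed torus. All other domains have area at least 2. A handle is determined by its boundary, so we may regard $\Hd$ as a subgraph of $\C(S)$. Two distinct handles are either disjoint or cross. Any two distinct curves in a handle cross and fill the handle. If a handle is disjoint from each of several other handles, then it is disjoint from the subsurface they fill.

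\p{The standard chain} Let $c_1,\dots,c_{2g+1}$ be the standard chain on $S$, so that consecutive curves meet once and the others are disjoint. Let $a_i$ be the handle filled by $c_i$ and $c_{i+1}$. Distinct handles $a_i$ and $a_j$ cross if $|i-j|\le2$ and are disjoint otherwise.

\subsection{Powers of twists}

For curves $x$ and $y$ crossing a curve $s$, let $d_s(x,y)$ be the distance between their projections to the annulus about $s$. It satisfies the triangle inequality and is bounded in terms of $i(x,y)$. We use the bounded geodesic image theorem \cite[Theorem 3.1]{MM} in this form: there is an $M$ such that, if $s$ lies in a domain $U$ and crosses every vertex of a geodesic from $x$ to $y$ in $\C(U)$, then $d_s(x,y)\le M$.

The following is due to Dahmani, Hagen and Sisto \cite[Corollary 3.6]{DHS}; see also \cite{MS}. It holds for punctured surfaces as well.

\begin{thm}\label{green}
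Fix $\Theta>0$. For deep $K$ there is a function from $N$ to a well-ordered set, called complexity, with the following property. For each nontrivial $n\in N$ and each curve $x$, there are a curve $s$ and a power $t$ of $T_s^K$ such that $tn$ has smaller complexity than $n$, and one of the following holds:
\begin{enumerate}
\item $s$ does not cross $x$;
\item $s$ crosses both $x$ and $nx$, and $d_s(x,nx)>\Theta$.
\end{enumerate}
\end{thm}

\subsection{Hierarchical hyperbolicity}

We refer to \cite{BHS2} for the general theory. The next theorem is due to Behrstock, Hagen, Martin and Sisto \cite[Theorems 2 and 7.1 and Section 8]{BHMS}. The structure comes from the action on $\C(S)/N$, so it is available for $G$ just as for its orientation preserving subgroup.

\begin{thm}\label{hhg}
For deep $K$, the group $G$ is hierarchically hyperbolic. The index set consists of the $N$--orbits of disjoint unions of domains, with the natural action of $G$. Two orbits are orthogonal if and only if they have disjoint representatives. The hyperbolic space $\CC\bar U$ is bounded if $U$ is disconnected, and is quasi-isometric to $\C(U)/\Stab_N(U)$ if $U$ is a domain.
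\end{thm}

As for any hierarchically hyperbolic group, $G$ acts acylindrically on the top space $\CC\bar S$ \cite[Theorem 14.3]{BHS1}, and there is a coarsely Lipschitz equivariant projection $\pi\colon G\to\CC\bar S$. Each $\bar U\ne\bar S$ determines, equivariantly, a uniformly bounded set $\rho(\bar U)\subset\CC\bar S$. The product region of $\bar U$ projects uniformly close to $\rho(\bar U)$.

\p{Hinges} The \emph{rank} $\nu$ of $G$ is the largest number of pairwise orthogonal indices with unbounded hyperbolic spaces. A set of $\nu$ such indices is a \emph{complete support set}. A \emph{hinge} is a pair $(\bar U,p)$, where $\bar U$ belongs to a complete support set and $p\in\partial\CC\bar U$. We call $\bar U$ its \emph{support}. Two hinges, or their supports, are \emph{compatible} if the supports are distinct and lie in a common complete support set.

Each hinge $(\bar U,p)$ determines a \emph{standard ray} in $G$, up to finite Hausdorff distance. Its projection to $\CC\bar U$ converges to $p$, and each of its other projections is bounded. Hinges on $j$ distinct members of a complete support set span a \emph{standard $j$--orthant}. This is a product of standard rays, lying in the product regions of the supports. Choosing two hinges on each member of a complete support set gives a \emph{standard flat}, which is coarsely a union of $2^\nu$ standard orthants. A \emph{quasiflat} is a quasi-isometrically embedded copy of $\mathbb R^\nu$.

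We need three results of Behrstock, Hagen and Sisto \cite[Theorem A, Lemma 4.11 and Lemma 4.18]{BHS3}.

\begin{thm}\label{flats}
The following hold in $G$.
\begin{enumerate}
\item Every quasiflat is at finite Hausdorff distance from a finite union of standard $\nu$--orthants.
\item The coarse intersection of two standard orthants is the standard orthant spanned by their common hinges.
\item If a quasiflat is at finite Hausdorff distance from a union of at most $m$ standard $\nu$--orthants, then it lies in the $L$--neighborhood of the hull of this union. Here $L$ depends only on $G$, $m$ and the constants of the quasiflat.
\end{enumerate}
\end{thm}

The only property of hulls that we use is that the hull of a set $Y$ projects under $\pi$ uniformly close to the geodesics joining points of $\pi(Y)$. Note that by (2), a standard ray lies in a bounded neighborhood of a standard orthant only if it is one of the rays spanning that orthant.

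\section{Lifting}\label{lift}

\subsection{Gluing configurations}

In this subsection $S$ may be any surface as in Theorem~\ref{curvequot}. The bending move in the next proof was used in \cite{DHS} and \cite{BHMS} to lift polygons. The point here is that it never disturbs an incidence that has already been arranged.

\begin{lem}[Gluing]\label{glue}
Fix $m$ and $D$. The following holds for deep $K$. Let $A_1,\dots,A_m$ be finite sets of curves, such that any two curves in the same set have intersection number at most $D$. Suppose we are given finitely many \emph{identifications}, each a pair $x\in A_i$, $y\in A_j$ with $y\in Nx$. Then there are $n_1,\dots,n_m\in N$ such that $n_ix=n_jy$ for every identification.
\end{lem}

\begin{proof}
Choose $\Theta$ so that $d_s(x_0,x_m)\le\Theta$ whenever $x_0,\dots,x_m$ are curves crossing $s$ and consecutive ones have intersection number at most $D$. Take $K$ as in Theorem~\ref{green}.

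We impose the identifications one at a time. Suppose that the earlier ones can be satisfied, and that the next one is $x\in A_i$, $y\in A_j$. Consider all tuples $(n_1,\dots,n_m)$ satisfying the earlier identifications, and all $n\in N$ with $n_jy=nn_ix$. Make a choice for which $n$ has least complexity. After replacing each $A_l$ by $n_lA_l$, we have $y=nx$. Suppose that $n\neq1$, and let $s$ and $t$ be given by Theorem~\ref{green} for $n$ and $x$.

If $s$ does not cross $x$, then $t$ fixes $x$. Translate every $A_l$ by $t$. This preserves the earlier identifications and replaces $n$ by $tn$, contrary to minimality.

Otherwise $s$ crosses $x$ and $y$, and $d_s(x,y)>\Theta$. Join two indices $l$ and $l'$ if there is an earlier identification between $A_l$ and $A_{l'}$ whose curve crosses $s$. Let $J$ be the component of $j$ in the resulting graph. If $i$ were in $J$, there would be a sequence of at most $m+1$ curves from $y$ to $x$, all crossing $s$, with consecutive ones in a common $A_l$. So $i\notin J$, by the choice of $\Theta$.

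Now translate $A_l$ by $t$ for $l\in J$ only. An earlier identification with exactly one index in $J$ concerns a curve that does not cross $s$, and $t$ fixes such a curve. So all earlier identifications are preserved. Again $n$ is replaced by $tn$, a contradiction. Hence $n=1$.
\end{proof}

Multiplying all the $n_l$ by $n_1^{-1}$, we may always assume that $n_1=1$.

Let $X$ be a $\Mod(S)$--invariant set of curves, regarded as an induced subgraph of $\C(S)$. In $X/N$, two distinct orbits are adjacent if they have disjoint representatives.

\begin{cor}[Graphs]\label{graphs}
Let $B\subset X$ be finite. For deep $K$:
\begin{enumerate}
\item the projection $B\to X/N$ is an embedding;
\item every embedding $B\to X/N$ lifts to an embedding $B\to X$;
\item if $h\in\Mod(S)$ fixes $\bar b$ for all $b\in B$, then some element of $Nh$ fixes $B$ pointwise.
\end{enumerate}
\end{cor}

\begin{proof}
(1) If $b,b'\in B$ lie in one orbit, then Lemma~\ref{glue} applied to the single set $B$ gives $b=b'$. If their orbits have disjoint representatives, glue this disjoint pair to $B$. It follows that $b$ and $b'$ are disjoint.

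(2) Choose a representative for the image of each vertex, and a pair of disjoint representatives for the image of each edge. Gluing these sets gives a lift that takes edges to edges. It is injective and preserves non-adjacency, because its projection does.

(3) Glue $hB$ to $B$, identifying $hb$ with $b$.
\end{proof}

\subsection{Domains}

We return to closed surfaces.

\begin{cor}[Orthogonality]\label{orth}
Fix $m$ and a finite list of pairs of domains $(U,V)$ with $U\cap V\ne\emptyset$. For deep $K$:
\begin{enumerate}
\item any $m$ or fewer pairwise orthogonal orbits of domains have pairwise disjoint representatives;
\item $\bar U$ and $\bar V$ are not orthogonal for any pair on the list;
\item if $a$ and $a'$ are handles, and $\bar a'$ is orthogonal to $\bar b$ for every handle $b$ disjoint from $a$, then $\bar a'=\bar a$.
\end{enumerate}
\end{cor}

\begin{proof}
Record a domain $U$ by the set $A(U)$ consisting of its boundary curves and one chosen curve inside it. These labelled curves determine $U$. If $nU$ and $n'V$ are disjoint, then $nA(U)\cup n'A(V)$ is a set of disjoint curves.

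For (1), take one such set for each pair of orbits, and glue it to the corresponding sets $A(U)$ and $A(V)$. For (2), gluing such a set to $A(U)\cup A(V)$ would show that $U$ and $V$ are disjoint.

For (3), we may fix $a$, since there is only one orbit of handles under $\Mod(S)$. Choose a finite set $B$ of handles filling the complement of $a$. For each $b\in B$ take disjoint representatives of $\bar a'$ and $\bar b$. Glue these pairs to $B$ along the copies of $b$, and to each other along the copies of $a'$. We obtain a representative of $\bar a'$ disjoint from every member of $B$, and it must be $a$.
\end{proof}

The following is a version, for subsurfaces, of an argument in \cite{DHS}.

\begin{lem}[Boundaries]\label{bdry}
For deep $K$, the boundary of $\CC\bar U$ is infinite for every domain $U$.
\end{lem}

\begin{proof}
The mapping class group of $U$ contains a convex cocompact free group of rank 2. An orbit of this group in $\C(U)$ is quasi-isometrically embedded and has uniformly bounded annular projections \cite{KL}. There are finitely many types of domains, so one bound $D$ serves for all of them. By Theorem~\ref{hhg}, it is enough to prove the following for deep $K$.

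\smallskip
\textsl{Let $x,y\in\C(U)$ satisfy $d_s(x,y)\le D$ for each curve $s\subset U$ crossing both. If $n\in N$ and $ny\in\C(U)$, then $d_U(x,ny)\ge d_U(x,y)$.}
\smallskip

Take a counterexample $(U,x,y,n)$ in which $n$ has least complexity. Then $n\ne1$. Apply Theorem~\ref{green} to $n$ and $y$, with $\Theta$ large compared to $D+M$. If $s$ does not cross $y$, then $(tU,tx,y,tn)$ is a counterexample of smaller complexity.

So $d_s(y,ny)>\Theta$. Since $y$ and $ny$ are both disjoint from $\partial U$, the curve $s$ cannot cross $\partial U$, and so it lies in $U$. Some vertex of a geodesic from $x$ to $ny$ in $\C(U)$ does not cross $s$, for otherwise $d_s(y,ny)\le D+M$. Applying $t$ to the part of the geodesic after this vertex shows that $d_U(x,tny)\le d_U(x,ny)$. Thus $(U,x,y,tn)$ is a counterexample of smaller complexity.
\end{proof}

\section{Nonseparating curves}\label{nonsep}

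In this section we prove Theorem~\ref{finite} and then pass to the quotient. Let $\lambda\colon B\to\Hd$ denote an embedding of a finite subset of $\Hd$. An assertion holds \emph{for large $B$} if there is a finite set $B_0$ such that it holds for every $\lambda$ whose domain $B$ contains $B_0$. Finitely many such assertions can be arranged at the same time.

\p{Sharing pairs} Call a two-holed torus $U\subset S$ \emph{nonseparating} if its complement is connected. Each handle in $U$ is obtained by cutting $U$ along a unique \emph{defining arc}, which joins the two components of $\partial U$. Two distinct handles in $U$ form a \emph{sharing pair} if their defining arcs are disjoint. Cutting along both arcs then leaves an annulus. Its core is the only curve that lies in both handles, and we say that they \emph{share} it.

This is the notion introduced in \cite{BM}. All sharing pairs are equivalent under $\Mod(S)$, and $\{a_i,a_{i+1}\}$ is a sharing pair for $c_{i+1}$. Sections~\ref{share} and~\ref{well} follow the scheme of \cite[Section 4]{BM}, but use only handles, and only finitely many at a time.

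\subsection{Detecting sharing pairs}\label{share}

\begin{lem}[Two-holed tori]\label{tori}
Let $U$ be a nonseparating two-holed torus. For large $B$ there is a nonseparating two-holed torus $U'$ such that a handle $a\in B$ lies in $U$ if and only if $\lambda(a)$ lies in $U'$.
\end{lem}

\begin{proof}
We may assume that $U$ is filled by $a_1$ and $a_2$. Its complement is then filled by $a_5,\dots,a_{2g}$. Suppose that $B$ contains all the $a_i$. Let $U'$ be the subsurface filled by $\lambda(a_1)$ and $\lambda(a_2)$, and let $V_i$ be the one filled by $\lambda(a_i),\dots,\lambda(a_{2g})$. These subsurfaces are connected, and $U'$ has area at least 2.

For $5\le i<2g$, the handle $\lambda(a_{i-2})$ meets $V_i$ and is disjoint from $V_{i+1}$. So $V_i$ has greater area than $V_{i+1}$, and $V_5$ has area at least $2g-4$. Since $U'$ and $V_5$ are disjoint, both bounds are equalities and $U'\cup V_5$ is dense in $S$. Thus $U'$, which contains a handle, is a nonseparating two-holed torus.

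A handle lies in $U$ exactly when it is disjoint from $a_5,\dots,a_{2g}$. It lies in $U'$ exactly when it is disjoint from their images. The lemma follows.
\end{proof}

\begin{lem}[Sharing pairs]\label{pairs}
If $\{a,b\}$ is a sharing pair, then so is $\{\lambda(a),\lambda(b)\}$ for large $B$.
\end{lem}

\begin{proof}
We may assume that $a=a_3$ and $b=a_4$. Set $x=a_6$ and $y=a_1$. These two handles are disjoint. Also, $x$ misses $a$ and crosses $b$, while $y$ misses $b$ and crosses $a$.

By Lemma~\ref{tori}, $\lambda(a)$ and $\lambda(b)$ lie in a nonseparating two-holed torus $U'$. The handle $\lambda(x)$ meets $U'$. It is not contained in $U'$, since it misses $\lambda(a)$. So its boundary crosses $\partial U'$, and contains an essential arc of $U'$ that lies in the pair of pants $U'-\lambda(a)$. Such an arc is either the defining arc of $\lambda(a)$, or a loop that cuts off an annulus containing this defining arc and a component of $\partial U'$. In the same way $\lambda(y)$ gives an arc for $\lambda(b)$, and the two arcs are disjoint.

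If one of the two arcs is a loop, the other cannot lie in the annulus it cuts off, because $\lambda(a)\ne\lambda(b)$. So in every case the defining arcs of $\lambda(a)$ and $\lambda(b)$ are disjoint.
\end{proof}

\p{Action on curves} Fix a sharing pair for each nonseparating curve $\beta$. For large $B$, the image of this pair is a sharing pair. We write $\beta'$ for the curve that the image shares.

\subsection{Independence of the pair}\label{well}

Let $F$ be the surface obtained by cutting $S$ along $\beta$. The handles containing $\beta$ correspond to the arcs in $F$ that join its two boundary components. Sharing pairs for $\beta$ correspond to pairs of disjoint such arcs with connected complement. A \emph{move} replaces $\{a,b\}$ by $\{a,c\}$, where the arcs of $a$, $b$ and $c$ are disjoint and have connected complement. In this case the three handles fill a subsurface of area 3.

Part (1) of the next lemma is deduced from a theorem of Harer in \cite{BM}. We prove both parts by Putman's method \cite{Pu}.

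\begin{lem}[Connectivity]\label{conn}
Let $\beta$ be a nonseparating curve.
\begin{enumerate}
\item Any two sharing pairs for $\beta$ differ by a sequence of moves.
\item Any two curves meeting $\beta$ once are joined by a sequence of such curves, in which consecutive ones are disjoint and have connected complement.
\end{enumerate}
\end{lem}

\begin{proof}
View $F$ as the double cover of a disk branched over points $p_1,\dots,p_{2g}$ on a horizontal line. The vertical segment from $p_i$ down to the boundary lifts to an arc $e_i$ joining the two components of $\partial F$. Any $2g-1$ of these arcs have connected complement.

Let $\Gamma$ be the mapping class group of $F$ relative to its boundary. It is generated by the Humphries twists \cite[Section 4.4]{FM}. These are the twists about the lifts of the segments $p_ip_{i+1}$, and about one lift of a round circle surrounding $p_1,\dots,p_4$. The first curves meet only $e_i$ and $e_{i+1}$, and the last meets only $e_1,\dots,e_4$.

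(1) All pairs of arcs taken from $e_2,\dots,e_{2g}$ are equivalent under moves. As $2g\ge6$, each generator fixes one such pair, and so preserves this equivalence class. Since $\Gamma$ acts transitively on the sharing pairs for $\beta$, the class contains all of them.

(2) Close up $e_1$ and $e_{2g}$ to disjoint curves in $S$. These meet $\beta$ once and have connected complement, and each generator fixes one of them. Since $\Gamma$ acts transitively on the curves meeting $\beta$ once, we conclude as before.
\end{proof}

\begin{prop}\label{contain}
If a handle $a$ contains the curve $\beta$, then $\lambda(a)$ contains $\beta'$ for large $B$.
\end{prop}

\begin{proof}
The handle $a$ belongs to a sharing pair for $\beta$. By Lemma~\ref{conn}(1), it suffices to show that a move from $\{a,b\}$ to $\{a,c\}$ does not change the curve shared by the image, for large $B$.

By Lemma~\ref{pairs}, any two of $\lambda(a)$, $\lambda(b)$ and $\lambda(c)$ form a sharing pair. By Lemma~\ref{tori}, $\lambda(c)$ does not lie in the two-holed torus $U'$ containing $\lambda(a)$ and $\lambda(b)$. The curves that $\lambda(c)$ shares with $\lambda(a)$ and with $\lambda(b)$ both lie in $U'$. If they were distinct they would fill $\lambda(c)$, which is impossible. So they are equal. This curve lies in both $\lambda(a)$ and $\lambda(b)$, and so it is the curve that they share.
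\end{proof}

\subsection{The mapping class}\label{homeo}

\begin{lem}[Intersections]\label{inter}
Let $\alpha$ and $\beta$ be nonseparating curves. For large $B$:
\begin{enumerate}
\item if $\alpha$ and $\beta$ are disjoint and have connected complement, then $\alpha'$ and $\beta'$ are distinct and disjoint;
\item if $i(\alpha,\beta)=1$ then $i(\alpha',\beta')=1$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) the curves lie in disjoint handles, and Proposition~\ref{contain} applies.

For (2), we may assume that $(\alpha,\beta)=(c_1,c_2)$, and we set $\gamma=c_3$. The handles $\lambda(a_1)$ and $\lambda(a_2)$ share $\beta'$ and lie in a two-holed torus $U'$. The first contains $\alpha'$ and the second contains $\gamma'$. By (1), $\alpha'$ and $\gamma'$ are distinct and disjoint, so they do not lie in a common handle. Hence neither is equal to $\beta'$.

Let $k=i(\alpha',\beta')\ge1$. These $k$ intersections all have the same sign, because the two curves lie in a handle. Cutting along $\beta'$ turns $\alpha'$ into $k$ parallel arcs. The arcs of $\gamma'$ are not parallel to them, since $\lambda(a_1)\ne\lambda(a_2)$. If $k\ge2$, two arcs of $\alpha'$ therefore bound a rectangle that contains no other arc of $\alpha'$ or $\gamma'$. An edge of this rectangle along $\beta'$ joins the two sides of $\alpha'$ in the complement of $\alpha'\cup\gamma'$. This is impossible, because $U'-\gamma'$ is planar.
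\end{proof}

Suppose that $i(\alpha,\beta)=1$. The curve $T_\alpha(\beta)$ lies in the handle filled by $\alpha$ and $\beta$, and meets each of them once. By Proposition~\ref{contain} and Lemma~\ref{inter}, for large $B$ there is a sign $\epsilon=\epsilon(\alpha,\beta)$ with
\begin{equation}\label{twist}
(T_\alpha(\beta))'=T_{\alpha'}^{\epsilon}(\beta').
\end{equation}

\begin{lem}[Signs]\label{signs}
Any two pairs of curves meeting once have the same sign for large $B$.
\end{lem}

\begin{proof}
First suppose that $\beta$ and $\gamma$ each meet $\alpha$ once, and are disjoint with connected complement. The same is true of $T_\alpha(\beta)$ and $T_\alpha(\gamma)$, so the images of these two curves are disjoint. But $T_{\alpha'}^{\epsilon}(\beta')$ and $T_{\alpha'}^{-\epsilon}(\gamma')$ have algebraic intersection number $\pm2$. Hence $\epsilon(\alpha,\beta)=\epsilon(\alpha,\gamma)$. By Lemma~\ref{conn}(2), the sign $\epsilon(\alpha,\beta)$ depends only on $\alpha$.

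Now let $\gamma=T_\alpha(\beta)$, so that $T_\beta(\gamma)=\alpha$. From $\gamma'=T_{\alpha'}^\epsilon(\beta')$ we get $T_{\beta'}^\epsilon(\gamma')=\alpha'$. Thus $\epsilon(\beta,\gamma)=\epsilon(\alpha,\beta)$, and so curves meeting once have the same sign. Any two nonseparating curves are joined by a sequence in which consecutive curves meet once \cite[Section 4.1]{FM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $c_0$ be a boundary curve of the two-holed torus filled by $c_1$, $c_2$ and $c_3$. The twists about the curves of $\mathbf c=\{c_0,\dots,c_{2g}\}$ generate the orientation preserving mapping class group. Any two curves of $\mathbf c$ either meet once, or are disjoint with connected complement.

For large $B$, Lemma~\ref{inter} shows that $c_1',\dots,c_{2g}'$ is a chain. So there is an $h\in\Mod(S)$ with $h(c_i)=c_i'$ for $1\le i\le2g$. There is a reflection preserving each of these $c_i$, so we may assume that $h$ preserves orientation exactly when $\epsilon(c_1,c_2)=1$. Only two nonseparating curves are disjoint from all the $c_i$ with $1\le i\le 2g$ and $i\ne4$. One is $c_0$, and the other is its image under the hyperelliptic involution of the chain. Composing $h$ with this involution if necessary, we have $h(c_0)=c_0'$.

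We claim that for each orientation preserving $w$, and for large $B$, we have $\beta'=h(\beta)$ for all $\beta\in w\mathbf c$. We induct on the word length of $w$. A curve of $wT_{c_j}^{\pm1}\mathbf c$ either belongs to $w\mathbf c$, or has the form $T_\alpha^{\pm1}(\beta)$ with $\alpha,\beta\in w\mathbf c$ meeting once. Since $T_\alpha^{-1}(\beta)=T_\beta(\alpha)$, we need only consider $T_\alpha(\beta)$. By \eqref{twist} and Lemma~\ref{signs},
\[ (T_\alpha(\beta))'=T_{h(\alpha)}^{\epsilon}(h(\beta))=h(T_\alpha(\beta)), \]
which proves the claim.

Each $a\in A$ is filled by two curves $\alpha$ and $\beta$. For large $B$, the handle $\lambda(a)$ contains $\alpha'=h(\alpha)$ and $\beta'=h(\beta)$, and so $\lambda(a)=h(a)$.
\end{proof}

\subsection{The quotient}\label{quot}

Here $S$ may again be any surface as in Theorem~\ref{curvequot}.

\begin{prop}\label{transfer}
Let $X$ be a $\Mod(S)$--invariant graph of curves that is finitely rigid and has a finite subset with trivial pointwise stabilizer. For deep $K$ and $K'$, if $\phi\colon X/N_K\to X/N_{K'}$ is an isomorphism, then $N_K=N_{K'}$ and $\phi$ is induced by a unique element of $G_K$.
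\end{prop}

\begin{proof}
Write $N=N_K$ and $N'=N_{K'}$. Choose a finite set $E\subset X$ that has trivial pointwise stabilizer and meets every $\Mod(S)$--orbit. Let $A$ be the union of $E$ and its translates by the members of a finite symmetric generating set of $\Mod(S)$. Let $B\supset A$ be given by finite rigidity. Take $K$ and $K'$ so that Corollary~\ref{graphs} holds for both $B$ and $E$. By part (3) of that corollary,
\begin{equation}\label{stab}
\text{a mapping class that fixes $N'e$ for all $e\in E$ lies in $N'$.}
\end{equation}

For $w\in\Mod(S)$, the map $b\mapsto\phi(Nwb)$ is an embedding of $B$ in $X/N'$. It lifts to an embedding in $X$. So there is an $h_w\in\Mod(S)$ with
\[ \phi(Nwa)=N'h_wa \qquad\text{for all } a\in A. \]
If $v$ is a generator and $e\in E$, then $N'h_wve=\phi(Nwve)=N'h_{wv}e$. By \eqref{stab}, $h_{wv}$ and $h_wv$ agree modulo $N'$. Setting $h=h_1$, we get $h_w\in N'hw$ for all $w$. Hence $\phi(Nx)=N'hx$ for all $x\in X$.

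In particular, for $n\in N$, the element $hnh^{-1}$ acts trivially on $X/N'$. So $N\subset N'$ by \eqref{stab}, and $N=N'$ by symmetry. Uniqueness also follows from \eqref{stab}.
\end{proof}

Let $S$ be closed of genus $g\ge3$. Then $\Mod(S)$ acts faithfully on $\Hd$, and a finite filling set of handles has finite stabilizer. So some finite set of handles has trivial pointwise stabilizer. By Theorem~\ref{finite}, the proposition applies to $\Hd$. This proves Theorem~\ref{handlequot}.

\section{Quasi-isometries}\label{qi}

Our goal in this section is to show that a quasi-isometry $f\colon G_K\to G_{K'}$ induces an isomorphism $\Hd/N_K\to\Hd/N_{K'}$. Throughout, $K$ and $K'$ are deep. The conditions imposed on them will not depend on $f$.

\subsection{Hinges}

A \emph{maximal system} is a family of disjoint domains in $S$ of the largest possible cardinality.

\begin{lem}[Rank]\label{rank}
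A maximal system has $\lfloor(3g-2)/2\rfloor$ members, of which at least $g-1$ are handles. Any two disjoint handles lie in a maximal system. The complete support sets of $G$ are exactly the images of maximal systems.
\end{lem}

\begin{proof}
If a disjoint family consists of $t$ handles and $u$ other domains, then $t\le g$ and $t+2u\le2g-2$. So $t+u\le(3g-2)/2$. Two disjoint handles extend to $g$ disjoint handles, whose complement contains $\lfloor(g-2)/2\rfloor$ disjoint four-holed spheres. This attains the bound. For a maximal system we have $2(t+u)\ge3g-3$, and so $t\ge g-1$. The last statement follows from Theorem~\ref{hhg}, Corollary~\ref{orth}(1) and Lemma~\ref{bdry}.
\end{proof}

The next proposition is a variant of \cite[Theorem 5.7]{BHS3}, of the kind used in \cite{MS}. We include the argument.

\begin{prop}\label{hinges}
There is a bijection $f^\sharp$ from the hinges of $G_K$ to those of $G_{K'}$ such that $f$ takes the ray of $\sigma$ to within finite Hausdorff distance of the ray of $f^\sharp(\sigma)$. Both $f^\sharp$ and its inverse preserve compatibility.
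\end{prop}

\begin{proof}
The two groups have the same rank $\nu$, by Lemma~\ref{rank}. Let $\Sigma$ consist of one hinge or of two compatible hinges, and let $O$ be the orthant it spans. By Lemma~\ref{bdry}, there are two standard flats whose common hinges are exactly those in $\Sigma$. Their coarse intersection is $O$. By parts (1) and (2) of Theorem~\ref{flats}, $f(O)$ is at finite Hausdorff distance from a finite union of standard orthants, each a face of a standard $\nu$--orthant.

If $\Sigma=\{\sigma\}$, this union is quasi-isometric to a ray. So it is coarsely a single standard ray, which defines $f^\sharp(\sigma)$. A quasi-inverse of $f$ gives the inverse of $f^\sharp$.

If $\Sigma=\{\sigma,\tau\}$, the union is quasi-isometric to a quadrant, so it contains a standard 2--orthant. The two hinges of this orthant are compatible. Their preimages under $f^\sharp$ have rays in a bounded neighborhood of $O$, and so are $\sigma$ and $\tau$. The same argument applies to the inverse.
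\end{proof}

\subsection{Recognizing handles}

The \emph{link} of a hinge is the set of hinges compatible with it. It depends only on the support. A link is a \emph{join} if it can be divided into two nonempty sets so that every member of one is compatible with every member of the other.

\begin{prop}\label{join}
The link of a hinge $(\bar U,p)$ is a join if and only if $U$ is not a handle.
\end{prop}

\begin{proof}
By Lemma~\ref{rank}, an orbit $\bar V$ is compatible with $\bar U$ exactly when it has a representative $V\neq U$ in a maximal system containing $U$.

Suppose that $U$ is not a handle, and fix a maximal system containing $U$. We claim that its other members do not all lie in one component $R$ of the complement of the closure of $U$. If they did, $R$ would have genus at least $g-1$, by Lemma~\ref{rank}. The surface $S-R$ is connected. If it has genus $k$ and $b$ boundary components, we would have $k+b\le2$. So $S-R$ would have area at most 1, whereas $U$ has area at least 2. This proves the claim.

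Let $R$ be a component that contains a member of the system. Every maximal system containing $U$ consists of $U$, a disjoint family of maximal size in $R$, and a disjoint family of maximal size in the other components. Any two such families can be combined, and by the claim both are nonempty. Hence each support in the link represented in $R$ is compatible with each one represented outside $R$, and in particular is distinct from it. So the link is a join.

Now suppose that $U=a$ is a handle. Its complement $R$ has genus at least 2 and is filled by handles, all of which are compatible with $a$. There are finitely many $\Mod(S)$--orbits of pairs $(a,V)$ with $V$ a domain in $R$. For each of them choose a handle in $R$ that meets $V$. Also fix a handle $b_0\subset R$. For each member $v$ of a finite generating set of the mapping class group of $R$, choose a handle in $R$ that crosses both $b_0$ and $vb_0$. This gives a finite list of intersecting pairs of domains, to which we apply Corollary~\ref{orth}(2).

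By the first choice, every hinge in the link is incompatible with the hinges on some handle in $R$. The mapping class group of $R$ acts transitively on the handles in $R$. So by the second choice, any two such handles are joined by a sequence of handles in $R$ in which consecutive ones have incompatible orbits. Hence the link is not a join.
\end{proof}

\begin{cor}\label{induced}
There is an isomorphism $f_*\colon\Hd/N_K\to\Hd/N_{K'}$ such that $f^\sharp$ takes the hinges supported on $\bar a$ to the hinges supported on $f_*(\bar a)$.
\end{cor}

\begin{proof}
By Propositions~\ref{hinges} and~\ref{join}, $f^\sharp$ and its inverse preserve the set of hinges supported on handles. By Lemma~\ref{rank}, two orbits of handles are compatible exactly when they are adjacent in the quotient of $\Hd$. By Corollary~\ref{orth}(3), two hinges supported on handles have the same link if and only if they have the same support.
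\end{proof}

\section{Proofs of the main theorems}\label{proofs}

Let $f\colon G_K\to G_{K'}$ be a quasi-isometry. By Corollary~\ref{induced} and Proposition~\ref{transfer}, we have $N_K=N_{K'}$, and $f_*$ is induced by some $h\in G=G_K$. The group $N_K$ acts trivially on $H_1(S;\mathbb Z/K)$, and a twist about a nonseparating curve acts there with order $K$. So $K$ divides $K'$, and by symmetry $K=K'$.

We now show that $f$ is close to left multiplication by $h$. In what follows, \emph{uniform} bounds depend only on $G$ and the constants of $f$.

\begin{lem}\label{top}
The distance from $\pi(f(x))$ to $\pi(hx)$ in $\CC\bar S$ is uniformly bounded.
\end{lem}

\begin{proof}
Fix a standard flat $F$ whose support set contains the orbit $\bar a$ of a handle. For $x\in G$, the quasiflat $f(xF)$ has uniform constants and passes uniformly close to $f(x)$. By Theorem~\ref{flats}(1), it is at finite Hausdorff distance from a finite union of standard $\nu$--orthants.

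The hinges of each of these orthants are the images under $f^\sharp$ of $\nu$ pairwise compatible hinges of $xF$, one on each support. So we need at most $2^\nu$ orthants, and each has a hinge supported on $f_*(x\bar a)=hx\bar a$. Each orthant therefore projects uniformly close to $\rho(hx\bar a)=hx\rho(\bar a)$, and so does the hull of their union. By Theorem~\ref{flats}(3), the same is true of $f(x)$. Finally, $hx\rho(\bar a)$ is uniformly close to $\pi(hx)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main2}]
Let $C$ be the bound in Lemma~\ref{top}, and let $o=\pi(1)$. The space $\CC\bar S$ is unbounded and the action of $G$ on it is cobounded and acylindrical. So there is a $t\in G$ such that only finitely many elements of $G$ move both $o$ and $to$ by at most $2C$.

For $x\in G$, write $f(x)=hxw$ and $f(xt)=f(x)b$. The element $b$ lies in a finite set that depends only on $t$ and the constants of $f$. Applying Lemma~\ref{top} at $x$ and at $xt$ gives
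\[ d(wo,o)\le C \qquad\text{and}\qquad d(wbo,to)\le C. \]
If $w_1$ and $w_2$ satisfy these inequalities for the same $b$, then $w_2w_1^{-1}$ moves both $o$ and $to$ by at most $2C$. So there are only finitely many possibilities for $w$, and $d(f(x),hx)$ is uniformly bounded.

For uniqueness, suppose that left multiplication by $k\in G$ is at bounded distance from the identity. Then $k$ fixes every hinge, and hence every vertex of $\Hd/N$. So $k=1$ by Theorem~\ref{handlequot}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg} and Main Theorem~\ref{main1}]
Main Theorem~\ref{main2} says that the map $G\to\QI(G)$ is an isomorphism. An isomorphism $\theta$ between finite index subgroups of $G$ defines a quasi-isometry, which is close to left multiplication by some $h$. For $y$ in the domain of $\theta$, the identity $\theta(yx)=\theta(y)\theta(x)$ shows that left multiplications by $hy$ and by $\theta(y)h$ are at bounded distance. Hence $\theta(y)=hyh^{-1}$.

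If an element centralizes a finite index subgroup, then left multiplication by it is at bounded distance from the identity, and so the element is trivial. This gives the uniqueness in Corollary~\ref{alg}, and the isomorphisms $G\cong\Aut(G)\cong\Comm(G)$. It also shows that $G$ is the automorphism group of its orientation preserving subgroup, which has index 2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigid}]
Let $q\colon\Gamma\to G$ be a quasi-isometry. Conjugating the left multiplications of $\Gamma$ by $q$ gives quasi-isometries $f_\gamma$ of $G$, whose constants do not depend on $\gamma$. Let $h_\gamma\in G$ be the element that Main Theorem~\ref{main2} assigns to $f_\gamma$. By uniqueness, $\gamma\mapsto h_\gamma$ is a homomorphism. By the uniform bound, it is at bounded distance from $q$. It is therefore a quasi-isometry, and so has finite kernel and finite index image.
\end{proof}

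\section{The curve graph}\label{curves}

Let $S$ be as in Theorem~\ref{curvequot}. Aramayona and Leininger showed that $\C(S)$ is an increasing union of finite subgraphs $B$ such that every locally injective simplicial map $B\to\C(S)$ is the restriction of an element of $\Mod(S)$ \cite{AL}. In particular, $\C(S)$ is finitely rigid.

For these surfaces $\Mod(S)$ acts faithfully on $\C(S)$, and a finite filling set of curves has finite stabilizer. So some finite set of curves has trivial pointwise stabilizer. Proposition~\ref{transfer} now applies with $X=\C(S)$, and Theorem~\ref{curvequot} follows.

\end{document}
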